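\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\title{Vector Bundles which Are Normal to\\ Real Analytic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
For odd $q\ge3$, we prove that every real vector bundle of rank $q$ over a
complex of dimension at most $4\lfloor q/3\rfloor+3$ is the normal bundle of a
real analytic Haefliger structure. In particular, on an open manifold, every
$k$-plane field of odd codimension $q\ge\max(3,3k-6)$ is homotopic to an
analytic foliation. For $q=3$, and for bundles whose only nonzero rational
Pontryagin class is $p_1$, we reach the optimal dimension $2q+1$.
\end{abstract}

Let $\Gamma$ be the groupoid of germs of analytic\footnote{Analytic always
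means real analytic. A manifold is open if it has no compact component.}
diffeomorphisms of $\mathbb R^q$, $B\Gamma$ its classifying space, and
$\nu:B\Gamma\to BO(q)$ the map induced by the derivative. Up to homotopy, an
analytic Haefliger structure of codimension $q$ on a CW complex $B$ is a map
$B\to B\Gamma$, and its composition with $\nu$ classifies the normal bundle.

Haefliger's theorem \cite{H1,H2} says that, on an open analytic manifold $M$,
such a structure together with an epimorphism of $TM$ onto its normal bundle is
homotopic to an analytic foliation with its natural projection. So the existence
of foliations depends on knowing which bundles are normal bundles. By Bott's
theorem \cite{Bo}, polynomials in their rational Pontryagin classes vanish in
degrees above $2q$. This condition is empty if $\dim B\le2q+1$, and the problem
is whether every bundle of rank $q$ over such a complex is a normal bundle.

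\begin{theorem}
Let $1\le r<q/2$ and let $E$ be a real vector bundle of rank $q$ over a CW
complex $B$ with
$$
\dim B\le 4\left\lfloor\frac{q-r}2\right\rfloor+3 .
$$
Assume that the rational Pontryagin classes $p_j(E)$ vanish for $j>r$. If $q$ is
even, assume also that the rational Euler class of $E$ vanishes on the
orientation cover. Then $E$ is the normal bundle of an analytic Haefliger
structure on $B$.
\end{theorem}

Take $r=\lfloor q/3\rfloor$ and $\dim B\le 4r+3$. Then the dimension bound holds
and the hypothesis on Pontryagin classes is automatic. An open manifold is
homotopy equivalent to a complex of smaller dimension, so we obtain:

\begin{corollary}
Let $q\ge3$ be odd and let $M$ be an open analytic manifold with
$\dim M\le4\lfloor q/3\rfloor+4$. Then every plane field of codimension $q$ on
$M$ is homotopic to the tangent field of an analytic foliation. The same is true
for even $q\ge4$ if the quotient bundle satisfies the condition on the Euler
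class.
\end{corollary}

\noindent{\bf Remark 1.} For $r=1$ and odd $q$, the bound in the Theorem is
$2q+1$. It is optimal: if $L$ is the Hopf bundle over $\mathbb CP^{q+1}$, then
$L\oplus\mathbb R^{q-2}$ violates Bott's condition. In particular, the problem
is completely solved for $q=3$. For larger $q$ the solution is partial. We reach
about $4q/3$ rather than $2q+1$ for arbitrary bundles, and we need the hypothesis
on the Euler class when $q$ is even. Foliations of closed manifolds are not
treated.

\medskip\noindent{\bf Remark 2.} In the smooth category, the problem is the
existence part of the Haefliger--Thurston conjecture, which predicts that the
homotopy fiber of $\nu$ is $2q$-connected; see \cite[Question 9.1]{NY} and the
survey \cite{Na}. There, Haefliger \cite{H1} proved that the fiber is
$q$-connected and Thurston \cite{Th} that it is $(q+1)$-connected. Thurston's
argument uses cut-off functions. In the analytic category, the general published
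results that I know are those of Haefliger, which settle the problem only for
$\dim B$ up to $q$ or $q+1$; see \cite{KMM} for recent work in codimension one.
Connectivity results of this kind give foliations with leaves of small bounded
dimension, whereas the Corollary allows leaves of any dimension $k$ once
$q\ge3k-6$. We obtain no new connectivity beyond degree $q$. Instead, we show
that the obstruction class vanishes.

\bigskip
The geometric content of the proof is the following lemma. Write
$\mathbb R^q=\mathbb R^m\times\mathbb C^r$, where $m=q-2r$. Let
$T=(\mathbb R/\mathbb Z)^r$ act by rotations of the complex coordinates, and let
$T_\infty=(\mathbb Q/\mathbb Z)^r$ be its torsion subgroup, with the discrete
topology.

\begin{lemma}[Main Lemma]
There exist a space $Y$ with an analytic Haefliger structure of codimension $q$,
a principal $T$-bundle $P\to Y$, and a map $BT_\infty\to Y$ such that:
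\begin{itemize}
\item[(i)] the normal bundle is $P\times_T\mathbb R^q$, and over $BT_\infty$ the
structure, the bundle $P$ and this identification are those given by the linear
action of $T_\infty$;
\item[(ii)] $\widetilde H_*(P;\mathbb F_p)=0$ for every prime $p$;
\item[(iii)] $H_*(P;\mathbb Q)$ is finite dimensional, and $P$ has a
$T$-equivariant self-map $\alpha$ such that $1$ is not an eigenvalue of
$\alpha_*$ on $\widetilde H_j(P;\mathbb Q)$ for $j\le2(q-r)$.
\end{itemize}
\end{lemma}
{\bf Proof.} We start from a classical example: the theta line bundle on a
symplectic torus is flat along a Lagrangian foliation, with holonomy in a
Heisenberg group. We let such a group rotate the complex coordinates $z_i$. Where
$z_i\ne0$, we use $\log|z_i|$ as one more variable on which the angles of
rotation may depend.

\smallskip{\sl The space $Y$.} Let $y_1,\ldots,y_m$ be the coordinates on
$\mathbb R^m$, and write $z_i=\exp(y_{m+i}+2\pi\sqrt{-1}\,\phi_i)$ when
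$z_i\ne0$. For $U\subset\{1,\ldots,r\}$, set
$$
A(U)=\{1,\ldots,m\}\cup\{m+i:i\in U\}.
$$
Let $L_U$ be the group of all transformations
$$
\begin{aligned}
y_a&\mapsto y_a+c_a+\sum_{b\in A(U),\ b<a}c_{ab}\,y_b, && a\in A(U),\\
\phi_i&\mapsto\phi_i+k_i+\sum_{a\in A(U)}k_{ia}\,y_a, && i=1,\ldots,r,
\end{aligned}
\eqno(1)
$$
with rational coefficients; the other $y_a$ are left fixed. This is the group of
rational points of a unipotent algebraic group, and $L_U\subset L_{U'}$ for
$U\subset U'$. The integer translations of the $\phi_i$ form a central subgroup,
and we put $\Lambda_U=L_U/\mathbb Z^r$.

For $V\supset U$, the group $\Lambda_U$ acts on the open set
$$
M_V=\{x=(y,z)\in\mathbb R^q:\ z_i\ne0\ \text{for}\ i\in V\}.
$$
Indeed, an element $g$ multiplies $z_i$ by
$e^{w_i}$, where $w_i=\Delta y_{m+i}+2\pi\sqrt{-1}\,\Delta\phi_i$ and $\Delta$
denotes the increment in (1). These increments depend only on the $y_a$ with
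$a\in A(U)$, which are analytic functions on $M_V$. Hence the action is analytic.

Order the pairs $U\subset V$ by putting $(U,V)\le(U',V')$ if
$U\subset U'\subset V'\subset V$. We define $Y$ as the homotopy colimit of the
Borel constructions $M_V\times_{\Lambda_U}E\Lambda_U$ over this poset, the maps
being induced by inclusions of sets and of groups. Taking germs gives compatible
functors from all the action groupoids to $\Gamma$, and thus a map
$Y\to B\Gamma$. The $T$-valued cocycle
$\Delta\phi=(\Delta\phi_1,\ldots,\Delta\phi_r)$ defines the bundle $P$. The
subgroup $T_\infty\subset\Lambda_\emptyset$ fixes the origin of $M_\emptyset$,
which gives the map $BT_\infty\to Y$.

\smallskip{\sl The normal bundle.} It is defined by the cocycle $Dg(x)$. Let
$D_0g(x)$ be the linear map which is the identity on $\mathbb R^m$ and multiplies
$z_i$ by $e^{w_i(g,x)}$. This is also a cocycle. Contracting $|e^{w_i}|$ to $1$
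shows that it defines $P\times_T\mathbb R^q$.

A simplex of $Y$ is given by a point $x$ and arrows $g_0=\mathrm{id},g_1,\ldots,
g_l$ from $x$ to its vertices. Trivialize both bundles by means of the first
vertex. At the point with barycentric coordinates $t_j$, map the first bundle to
the second by
$$
\sum_j t_j\,\bigl(D_0g_j(x)\bigr)^{-1}Dg_j(x). \eqno(2)
$$
The cocycle identities show that these maps agree on faces.

Suppose that all $z_i\ne0$, and use the frame
$\partial/\partial y_1,\ldots,\partial/\partial y_{m+r},
\partial/\partial\phi_1,\ldots,\partial/\partial\phi_r$. In this frame $D_0g$ is
the identity matrix and $Dg$ is lower triangular with ones on the diagonal. So
(2) has determinant $1$ on a dense set of points $x$, hence everywhere. It is
therefore an isomorphism of bundles, and it is the identity over $BT_\infty$.
This proves (i).

\smallskip{\sl The homology of $P$.} The part of $P$ over the piece $(U,V)$ is
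the Borel construction for the action
$(x,t)\mapsto(gx,t+\Delta\phi(g,x))$ of $L_U$ on $M_V\times\mathbb R^r$. The map
$$
M_V\times\mathbb R^r\to T^V=(\mathbb R/\mathbb Z)^V,\qquad
(x,t)\mapsto(\phi_i-t_i)_{i\in V},
$$
is an $L_U$-invariant homotopy equivalence, natural in $(U,V)$. Consequently
$$
P\simeq\operatorname*{hocolim}_{(U,V)}\ BL_U\times T^V .
$$

For $r=1$ the right-hand side is $BL_\emptyset\times D^2$ glued to
$BL_{\{1\}}\times S^1$ along its boundary. In general, the poset is the $r$-th
power of the one for $r=1$. Filter by decreasing $|U|$. The successive quotients
are wedges of the spaces
$$
(BL_U\times T^U)_+\wedge S^{2(r-|U|)} .
$$
If all the groups are replaced by trivial ones, we get the corresponding
filtration of the polydisc $(D^2)^r$, which is a retract of our filtered space.
So, with coefficients in any field, there is a spectral sequence converging to
$\widetilde H_*(P)$ whose first page, graded by total degree $j$, is
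$$
\bigoplus_U\ \bigoplus_{a+b+2(r-|U|)=j}
\widetilde H_a(BL_U)\otimes H_b(T^U). \eqno(3)
$$

The group $L_U$ is an iterated central extension of copies of $\mathbb Q$, so its
reduced homology with coefficients in $\mathbb F_p$ vanishes. This proves (ii).
Its rational homology is naturally that of its Lie algebra $\mathfrak l_U$
\cite{Pi}, and so it is finite dimensional.

\smallskip{\sl The map $\alpha$.} Choose distinct primes
$\lambda_1,\ldots,\lambda_{m+r}$. Multiply each $y_a$ by $\lambda_a$ and leave
the angles fixed. On the complex coordinates this is the homeomorphism
$z_i\mapsto|z_i|^{\lambda_{m+i}-1}z_i$. It preserves every $M_V$, normalizes every
$L_U$, and preserves the cocycle $\Delta\phi$. Hence it induces a $T$-equivariant
map $\alpha:P\to P$. In (3), this map acts trivially on $H_*(T^U)$.

Fix $U$ and set $k=m+|U|$. We claim that $1$ is not an eigenvalue on
$H^a(\mathfrak l_U)$ for $0<a\le2k$. We have
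$\mathfrak l_U=\mathfrak n\ltimes\mathfrak h$, where
$\mathfrak n\subset\mathfrak{gl}_k$ consists of the strictly lower triangular
matrices and $\mathfrak h$ is spanned by the vector fields
$$
\frac\partial{\partial y_a},\qquad y_a\frac\partial{\partial\phi_i},\qquad
\frac\partial{\partial\phi_i}\qquad (a\in A(U),\ 1\le i\le r).
$$
The group $GL_k$ acts on $\mathfrak h$ by linear changes of the $y_a$, extending
the action of $\mathfrak n$, and $\alpha$ acts as a diagonal matrix. The
$\lambda_a$ are multiplicatively independent, so the eigenvalue $1$ corresponds
exactly to the weight zero of the diagonal torus.

Kostant's theorem \cite{Ko} gives the weights of $H^*(\mathfrak n;R)$ for an
irreducible algebraic representation $R$ of $GL_k$. They are the
$w(\mu+\rho)-\rho$, where $\mu$ is the highest weight, $\rho$ is the half-sum of
the positive roots, and $w$ runs over the Weyl group, contributing in the degree
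equal to its length. Such a weight is zero only for $\mu=0$ and $w=1$. The
Hochschild--Serre spectral sequence therefore identifies the weight zero part of
$H^*(\mathfrak l_U)$ with $H^*(\mathfrak h)^{GL_k}$.

Let $\eta_a,\ell_{ia},\theta_i$ be the basis dual to the above basis of
$\mathfrak h$. Up to a common sign,
$$
d\eta_a=d\ell_{ia}=0,\qquad d\theta_i=x_i:=\sum_a\eta_a\ell_{ia}.
$$
By the first fundamental theorem of invariant theory, the invariant cochains are
generated by the $\theta_i$ and the $x_i$. Monomials of degree greater than $k$
in the $x_i$ vanish. Those of degree at most $k$ are linearly independent, as one
sees from the coefficients of the products
$\eta_{a_1}\ell_{i_1a_1}\cdots\eta_{a_j}\ell_{i_ja_j}$. So the invariant complex
is the truncated Koszul complex
$$
\Lambda(\theta_1,\ldots,\theta_r)\otimes
\mathbb Q[x_1,\ldots,x_r]/(x_1,\ldots,x_r)^{k+1}.
$$
It agrees with the full Koszul complex up to degree $2k+1$, and thus has no
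cohomology in degrees $1,\ldots,2k$. The claim follows.

Hence the eigenvalue $1$ can occur in (3) only for
$$
j>2(m+|U|)+2(r-|U|)=2(q-r).
$$
This proves (iii). \hfill$\square$

\medskip
Let $F$ be the homotopy fiber of $\nu$. It classifies analytic Haefliger
structures with a trivialized normal bundle. We need a basic connectivity
estimate, for which no novelty is claimed. Below degree $q$ it is due to
Haefliger \cite{H1}, and in degree $q$ we adapt his idea \cite{H2} of using the
uniqueness of analytic structures.

Two published facts are used. First, smooth maps between analytic manifolds can
be approximated by analytic ones (Grauert--Morrey, see \cite{Gr}). The second is
Eliashberg's folding theorem \cite{El}, \cite[2.1.3]{Gv}. Suppose that $q\ge2$,
that a map $D^q\to\mathbb R^q$ is an immersion near the boundary, and that its
differential there extends to a bundle isomorphism over $D^q$. Then the map can
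be changed in the interior so that its only singularities are folds.

\begin{lemma}
For $q\ge2$, the space $F$ is $q$-connected.
\end{lemma}
{\bf Proof.} The foliation by points of a framed analytic $q$-manifold $W$ gives
a map $\chi:W\to F$. An analytic immersion $W\to\mathbb R^q$, together with a
homotopy from its differential to the framing, gives a null-homotopy of $\chi$.
Such data exist if $W$ is open, by the Smale--Hirsch theorem and approximation.

Let $j<q$. Haefliger's theorem, applied to $W=S^j\times\mathbb R^{q-j}$, shows
that every map $W\to F$ is homotopic to a map of the form $\chi$. So
$\pi_jF=0$. By the Hurewicz theorem, it remains to show that each map $S^q\to F$
is zero in homology.

We may assume that the structure is the standard foliation by points on one
hemisphere, with a fold along the equator. On the other hemisphere, regard it as
a foliation of a neighborhood of the zero section of $D^q\times\mathbb R^q$, and
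take a fine triangulation of $D^q$. By the Gromov--Phillips theorem \cite{Gv}, a
$C^0$-small deformation makes the section transverse to the foliation near the
$(q-1)$-skeleton, with differential homotopic to the framing. Each $q$-simplex
lies in a foliation chart, so the folding theorem applies to it.

Now $S^q$ is cut along fold hypersurfaces into compact pieces. On each piece the
structure is induced from an open framed analytic manifold, obtained by adding an
outer collar to that piece. The two manifolds adjacent to a fold $\Sigma$ share
the same two-sided collar $C\cong\Sigma\times(-1,1)$.

Choose a null-homotopy on each of these manifolds by means of an immersion. Our
homology class becomes a sum of classes $c(f,f')$, one for each fold $\Sigma$.
Here $f,f':C\to\mathbb R^q$ are the two immersions, and $c(f,f')$ is obtained by
joining the two null-homotopies of $\chi|_\Sigma$. By the Smale--Hirsch theorem,
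the homotopy between their differentials is realized by a path of immersions.
These may be taken analytic on a smaller collar. Since $c$ is additive along the
path, we may assume that $f'=f\circ g$, where $g$ is an analytic embedding of a
smaller collar which is $C^1$-close to the inclusion.

For an embedding $g$ given with an isotopy from the inclusion, let
$[g]\in H_q(F)$ be the class of its mapping torus. That is, we move $\Sigma$ to
$g(\Sigma)$ in $C$ and return by the homotopy $\chi\circ g\simeq\chi$. Then
$c(f,f\circ g)=\pm[g]$, and the class $[g]$ is additive under composition.

Fix in advance a small shift $\tau$ along an analytic vector field transverse to
$\Sigma$. Gluing the two ends of the region between $\Sigma$ and $\tau g(\Sigma)$
by $\tau g$ gives a closed framed analytic manifold $W_g$, and
$[\tau g]=\chi_*[W_g]$. For $g$ close to the inclusion, $W_g$ is diffeomorphic to
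$W_{\mathrm{id}}$ by a map that respects orientations and, up to homotopy,
framings. After approximation this map is analytic. Hence $[\tau g]=[\tau]$, and
$[g]=0$. \hfill$\square$

\medskip
Set $G=O(q)$. By a $G$-spectrum we mean a spectrum with an action of $G$ or,
equivalently, a bundle of spectra over $BG$. Equivalences, rationalizations and
completions are taken on the underlying spectra. Let $\mathbb S$ be the sphere
spectrum with the trivial action.

The bundle $E$ pulls a $G$-spectrum $K$ back to $B$. We denote the group of
homotopy classes of sections by $H^0(B;K)$. This group vanishes if $\pi_jK=0$ for
all $j\le\dim B$.

\begin{definition}
Given a map $X\to BG$, let $P_X$ be the induced principal $G$-bundle and $I(X)$
the fiber of the augmentation $\Sigma^\infty_+P_X\to\mathbb S$. We denote the
connecting map by $o(X):\mathbb S\to\Sigma I(X)$, and its pull-back to $B$ by
$o_E(X)\in H^0(B;\Sigma I(X))$.
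\end{definition}

These classes are natural in $X$. The class $o_E(X)$ vanishes exactly when the
augmentation has a section over $B$. It is the stable obstruction to lifting used
by Klein and Williams \cite{KW}.

\begin{lemma}
Suppose that $q\ge2$, $\dim B\le2q+1$ and $o_E(B\Gamma)=0$. Then $E$ is the
normal bundle of an analytic Haefliger structure.
\end{lemma}
{\bf Proof.} We have $P_{B\Gamma}\simeq F$. Let $Q_1F$ be the homotopy fiber of
$\Omega^\infty\Sigma^\infty_+F\to\Omega^\infty\mathbb S$ over the unit. By
assumption, the bundle over $B$ with fiber $Q_1F$ has a section. By Lemma 2 and
the Freudenthal theorem, the natural map $F\to Q_1F$ is $(2q+1)$-connected. So
the section lifts to the bundle with fiber $F$, and this is a lift of
$B\to BG$ to $B\Gamma$. \hfill$\square$

\medskip
The next two lemmas use the Becker--Gottlieb transfer \cite{BG}. For a compact
Lie group $H$ and a closed subgroup $H'$, this is a map of $H$-spectra
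$\mathbb S\to\Sigma^\infty_+H/H'$ whose composition with the augmentation has
degree equal to the Euler characteristic $\chi(H/H')$.

\begin{lemma}
Under the hypotheses of the Theorem, the image of $o_E(Y)$ in
$H^0(B;\Sigma I(Y)_{\mathbb Q})$ is zero.
\end{lemma}
{\bf Proof.} All spectra in this proof are rationalized. Put $n=q-r$ and
$d=4\lfloor n/2\rfloor+3$. We pass from $T$ to $H=SO(2r+1)$, and then to $G$.

Let $J$ be the fiber of the map of $T$-spectra $\Sigma^\infty_+P\to\mathbb S$,
and $o:\mathbb S\to\Sigma J$ the connecting map. Then
$\pi_*J=\widetilde H_*(P;\mathbb Q)$. Write the characteristic polynomial of
$\alpha$ on this space as $(t-1)^ah(t)$, with $h(1)\ne0$. Let $J'$ and $J''$ be
the mapping telescopes of $h(\alpha)$ and $\alpha-1$ respectively. The natural
map $J\to J'\times J''$ is an equivalence of $T$-spectra, and $\pi_*J'$ is the
generalized eigenspace of the eigenvalue $1$.

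By naturality $\alpha\circ o\simeq o$, so the component of $o$ in $\Sigma J''$ is
zero. Thus $o$ factors through $\Sigma J'$. By part (iii) of the Main Lemma, the
homotopy of $\Sigma J'$ lies in degrees at least $2n+2$.

The group $T$ is a maximal torus of $H$, and $\chi(H/T)\ne0$. So the transfer
gives a rational section $s:\mathbb S\to\Sigma^\infty_+H/T$ of the augmentation.
The obstruction to lifting $s$ to $\Sigma^\infty_+(H\times_TP)$ is the composition
of $s$ with $H_+\wedge_To$. It factors through a map of $H$-spectra
$$
\mathbb S\to K:=\Sigma H_+\wedge_TJ',
$$
and the homotopy of $K$ also lies in degrees at least $2n+2$. Now
$H^j(BH;\mathbb Q)=0$ unless $4$ divides $j$, and there is no multiple of $4$
with $2n+2\le j\le d$. Hence this map lifts to the $d$-connected cover
$K_{>d}$ of $K$.

Next we show that $\Sigma^\infty_+G/H\to\mathbb S$ has a section over $B$. The
ring $H^*(BH;\mathbb Q)$ is the quotient of the polynomial ring
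$H^*(BSO(q);\mathbb Q)$ by some of its generators: the $p_j$ with $r<j<q/2$ and,
for even $q$, the Euler class. So $BH_{\mathbb Q}$ is the homotopy fiber of the
map from $BSO(q)_{\mathbb Q}$ to the product of Eilenberg--MacLane spaces given
by these classes.

By hypothesis, these classes vanish on the orientation cover of $B$. Therefore
the fiberwise rationalization of the bundle with fiber $SO(q)/H$ has a section on
that cover. It follows that the rationalization of $o_E(BH)$ vanishes there.
Pull-back to a double cover is rationally injective, so it vanishes on $B$. Let
$\sigma$ be a resulting section of $\Sigma^\infty_+G/H$ over $B$.

Compose $\sigma$ with $G_+\wedge_Hs$. We obtain a section of
$\Sigma^\infty_+G/T\to\mathbb S$ over $B$. By part (i) of the Main Lemma,
$P_Y=G\times_TP$. The obstruction to lifting our section to
$\Sigma^\infty_+P_Y$ comes from the group $H^0(B;G_+\wedge_HK_{>d})$. This group
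is zero because $\dim B\le d$. \hfill$\square$

\medskip
It remains to remove the denominators. We use torsion in the normalizer of a
maximal torus, as in the study of Lie groups made discrete \cite{Mi}. Set
$l=\lfloor q/2\rfloor$, and let $N\subset G$ be the normalizer of the standard
maximal torus, which contains $T$. It is the semidirect product of this torus and
a finite group. Replacing the torus by its torsion subgroup, we get a discrete
group $N_\infty\supset T_\infty$.

The linear action of $N_\infty$ defines a map $BN_\infty\to B\Gamma$. By part (i)
of the Main Lemma, it agrees with $Y\to B\Gamma$ on $BT_\infty$. Hence the
homotopy pushout
$$
Z=BN_\infty\cup_{BT_\infty}Y
$$
maps to $B\Gamma$.

\begin{lemma}
If the rationalization of $o_E(Z)$ is zero, then $o_E(Z)=0$.
\end{lemma}
{\bf Proof.} The spaces $P_Y$ and $P_{BT_\infty}$ fiber over $G/T$, with fibers
$P$ and $B\mathbb Q^r$ respectively. Both fibers have the mod $p$ homology of a
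point for every prime $p$; for $P$ this is part (ii) of the Main Lemma. So
$P_{BT_\infty}\to P_Y$ is an isomorphism in mod $p$ homology. The same is then
true of its pushout $P_{BN_\infty}\to P_Z$. It is also true of
$P_{BN_\infty}\to P_{BN}\simeq G/N$, whose homotopy fiber is $B\mathbb Q^l$.

Write $K^\wedge$ for the product of the $p$-completions of a spectrum $K$. We
have obtained equivalences of $G$-spectra
$$
I(Z)^\wedge\ \longleftarrow\ I(BN_\infty)^\wedge\ \longrightarrow\
I(BN)^\wedge, \eqno(4)
$$
which identify the completions of the three classes $o$.

The closed manifold $G/N$ has the rational homology of a point. This has two
consequences. First, $\chi(G/N)=1$, so the transfer splits the augmentation and
$o(BN)=0$. By (4), the completion of $o(Z)$ is zero.

Second, all homotopy groups of $I(BN)$ are finite. So $I(BN)^\wedge\simeq I(BN)$,
and $I(Z)^\wedge$ is rationally trivial. The natural map
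$$
I(Z)\to I(Z)_{\mathbb Q}\times I(Z)^\wedge
$$
is therefore an equivalence both rationally and modulo every prime, and hence an
equivalence. Both components of $o_E(Z)$ vanish. \hfill$\square$

\medskip\noindent{\bf Proof of the Theorem.} Lemma 4 and naturality for the map
$Y\to Z$ show that $o_E(Z)$ is rationally zero. Then $o_E(Z)=0$ by Lemma 5, and
naturality for $Z\to B\Gamma$ gives $o_E(B\Gamma)=0$. Since $r\ge1$, we have
$q\ge3$ and
$$
\dim B\le2(q-r)+3\le2q+1 .
$$
So Lemma 3 applies, and $E$ is the normal bundle of an analytic Haefliger
structure. \hfill$\square$

\end{document}
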